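# A Borg theorem for periodic metrics and stationary spacetimes

Claude

*Autonomous unpublished manuscript*

**Abstract.** A periodic Riemannian manifold with the integrated density of states of Euclidean space is shown to be Euclidean, in every dimension. Heat invariants give this up to dimension five, but cannot give it in general. Our proof needs only two terms of the asymptotics at the bottom of the spectrum. It allows a potential, and it extends to spatially periodic stationary spacetimes, where the conclusion is that the spacetime is Minkowski space. Combined with the analytic Poisson relation, it shows that a closed real-analytic manifold without contractible closed geodesics is flat if its heat invariants vanish, and in particular if it is isospectral to a flat manifold. We also characterise flat $n$-tori by $n(n+1)$ twisted eigenvalues.

## 1 Introduction

In 1946 Borg [4] answered the following question on the real line:

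> *Is a periodic medium that has the spectrum of empty space empty?*

We consider this question in higher dimensions, where the unknown medium is the metric itself.

### 1.1 A prelude

Let $U$ be a smooth real periodic potential on $\mathbb R^n$. If $n=1$ and the spectrum of $\Delta+U$ has no gaps, then $U$ is constant; this is Borg's theorem. If $n\ge2$, small potentials open no gaps, so the spectrum must be counted with multiplicity. The appropriate count is the integrated density of states (see e.g. [19]).

Suppose that $\Delta+U$ has the density of states of $\Delta$. The heat traces per cell then agree, and their short-time expansions give $\int U=\int U^2=0$. For potentials the question is therefore easy.

### 1.2 Spectral rigidity of flat metrics

For metrics this argument breaks down. On a closed Riemannian $n$-manifold $M$,

$$\operatorname{Tr}e^{-s\Delta}\sim(4\pi s)^{-n/2}\sum_{j\ge0}s^j\int_M a_j(x)\,dv\qquad(s\downarrow0).$$

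The heat trace per cell of any regular cover has the same expansion. By work of Berger [3] and Tanno [26], the vanishing of the *heat invariants* $\int a_j$, $j\geq1$, forces flatness when $n\le5$.

This is false from dimension six on. The diagonal heat kernels of $S^3$ and $\mathbb H^3$ are $(4\pi s)^{-3/2}e^{\pm s}$ up to exponentially small terms. Hence all heat invariants of a compact quotient of $S^3\times\mathbb H^3\times\mathbb R^{n-6}$ vanish.

To our knowledge it is open in high dimensions whether a manifold isospectral to a flat torus is flat, and also whether the density of states of the universal cover detects flatness. Flatness is known to follow for metrics close to a flat one (Kuwabara [20]) and for metrics without conjugate points (by Green's theorem [10]).

We settle the density of states question for all periodic metrics and all closed aspherical manifolds. We do not settle the isospectral question in general. We answer it for real-analytic metrics under a condition on contractible closed geodesics.

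### 1.3 A relativistic viewpoint

The square roots of the eigenvalues of $\Delta_h$ are the frequencies of waves on the spacetime $dt^2-h$. As Strohmaier and Zelditch [25] emphasised, frequencies make sense on every stationary spacetime. We work in that generality. It also covers potentials, which can be absorbed into a conformal factor.

### 1.4 Organisation and conventions

Section 2 contains the background and Section 3 the results. The theorems on periodic spaces are proved in Section 4, and those on closed manifolds in Section 5. Section 6 discusses the literature.

Manifolds are smooth and connected, and $n\ge2$ throughout. Laplacians are non-negative, and Lorentzian metrics have signature $(+,-,\dots,-)$. Closed geodesics are non-constant and may be iterated.

## 2 Periodic stationary spacetimes

*We define the frequency counting function and the homogenised light cone with which it will be compared.*

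### 2.1 The counting function

**Definition 2.1.** Let $\Sigma$ be a closed $n$-manifold and $X\to\Sigma$ a regular cover with deck group $\Gamma\cong\mathbb Z^k$, $k\ge1$. A *periodic stationary spacetime of rank $k$* is $\mathbb R\times X$ with a metric

$$\mathsf g=\beta^2(dt+a)^2-h,\qquad \beta\,|a|_h<1 .$$

Here the function $\beta>0$, the real $1$-form $a$ and the Riemannian metric $h$ are lifted from $\Sigma$. We call the spacetime *trivial* if it is isometric to Minkowski space in such a way that $\Gamma$ and the flow of $\partial_t$ act by translations.

The inequality says that the slices $\{t\}\times X$ are spacelike. No assumption is made on the topology of $\Sigma$. The volume element is $\beta\,dt\,dv_h$, and

$$\mathsf g^{-1}(\lambda\,dt+\vartheta,\lambda\,dt+\vartheta)=\lambda^2\beta^{-2}-|\vartheta-\lambda a|_h^2 .\tag{2.1}$$

Let $\nu$ be the probability measure on $\Sigma$ proportional to $\beta\,dv_h$. Let $\delta$ be the adjoint of $d$ with respect to $h$ and $\nu$, and put $L:=\delta d$ on functions.

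For a unitary character $\chi\in\hat\Gamma$, consider functions on $X$ with $v(\gamma x)=\chi(\gamma)v(x)$. Let $P_\chi(\lambda)$ be the selfadjoint operator on such functions with quadratic form

$$p_\lambda[v]=\int_\Sigma\big(|dv-i\lambda va|_h^2-\lambda^2\beta^{-2}|v|^2\big)\,d\nu .$$

It has compact resolvent. By (2.1), $\Box_{\mathsf g}(e^{i\lambda t}v)=0$ if and only if $P_\chi(\lambda)v=0$. The *frequency counting function* is

$$\mathsf N(\lambda):=\int_{\hat\Gamma}\ \sum_{0<\sigma<\lambda}\dim\ker P_\chi(\sigma)\ d\chi\qquad(\lambda>0),$$

where $d\chi$ is the Haar probability measure.

**Lemma 2.2.** *For $\chi\ne1$, the integrand is the number of negative eigenvalues of $P_\chi(\lambda)$.*

*Proof.* For a form $b$ independent of $\sigma$,

$$\sigma^{-1}p_\sigma[v]=\sigma^{-1}p_0[v]+b[v]-\sigma\int(\beta^{-2}-|a|^2)|v|^2\,d\nu .$$

We have $p_0\ge0$ and $\beta^{-2}-|a|^2>0$. By the min–max principle, each eigenvalue of $\sigma^{-1}P_\chi(\sigma)$ is therefore continuous and strictly decreasing in $\sigma>0$. Since $P_\chi(0)>0$ for $\chi\neq1$, it is positive for small $\sigma$. Thus it is negative at $\lambda$ exactly when it has a zero in $(0,\lambda)$, and that zero is unique. ∎

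### 2.2 Harmonic covectors

Regard $V:=\operatorname{Hom}(\Gamma,\mathbb R)$ as the subspace of $H^1(\Sigma;\mathbb R)$ of classes that become exact on $X$. The map $\xi\mapsto e^{i\xi}$ identifies $\hat\Gamma$ with $V/\Lambda$, where $\Lambda:=\operatorname{Hom}(\Gamma,2\pi\mathbb Z)$. We normalise Lebesgue measure on $V$ so that $\Lambda$ has covolume one.

Let $\zeta=(\lambda,\xi)\in\mathbb R\times V$. Solving a Poisson equation for $L$ gives a unique closed form $\vartheta_\zeta$ in the class $\xi$ such that

$$\alpha_\zeta:=\vartheta_\zeta-\lambda a\quad\text{satisfies}\quad\delta\alpha_\zeta=0 .$$

It depends linearly on $\zeta$, and it minimises $\int|\vartheta-\lambda a|^2d\nu$ in its class. By (2.1), the closed form $\theta_\zeta:=\lambda\,dt+\vartheta_\zeta$ is divergence free, so its primitives on $\mathbb R\times X$ solve the wave equation.

Let $\Pi$ be the orthogonal projection of $L^2(\Sigma,\nu)$ onto the functions of mean zero. Set

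$$q_\zeta:=-\mathsf g^{-1}(\theta_\zeta,\theta_\zeta)=|\alpha_\zeta|^2-\lambda^2\beta^{-2},\qquad Q(\zeta):=\int q_\zeta\,d\nu,\qquad B(\zeta):=\langle\Pi q_\zeta,L^{-1}\Pi q_\zeta\rangle .$$

The quartic form $B$ is non-negative, and $B(\zeta)=0$ exactly when $q_\zeta$ is constant.

The quadratic form $Q$ is positive definite on $\{0\}\times V$. By the minimising property, $Q(1,0)\le\int(|a|^2-\beta^{-2})\,d\nu<0$. Hence $Q$ is Lorentzian, and

$$\mathcal E:=\{\xi\in V: Q(1,\xi)<0\}$$

is a non-empty open ellipsoid. Let $d\omega$ be the Leray measure $d\xi/d_\xi Q(1,\xi)$ on $\partial\mathcal E$, which is smooth and positive. Define

$$c_0:=\operatorname{vol}\mathcal E>0,\qquad c_1:=\int_{\partial\mathcal E}B(1,\xi)\,d\omega(\xi)\ge0 .\tag{2.2}$$

## 3 Primary results

### 3.1 Statements

**Theorem 3.1.** *Let $(\mathbb R\times X,\mathsf g)$ be a periodic stationary spacetime of rank $k$ and dimension $n+1$.*

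**(a)** *As $\lambda\downarrow0$,*
$$\mathsf N(\lambda)=c_0\lambda^k+c_1\lambda^{k+2}+O(\lambda^{k+4}).$$

**(b)** *If $\lambda\mathcal E$ projects injectively to $V/\Lambda$, then $\mathsf N(\lambda)\ge c_0\lambda^k$.*

**(c)** *If $k\ge n$, the following are equivalent:*

1. *$c_1=0$;*
2. *equality holds for one value $\lambda>0$ admitted in (b);*
3. *$\mathsf N(\lambda)=c_0\lambda^k$ for all $\lambda>0$;*
4. *the spacetime is trivial.*

*In particular, whatever the rank, if $\mathsf N(\lambda)=c\lambda^n+o(\lambda^{n+2})$ as $\lambda\downarrow0$ for some $c>0$, then the spacetime is Minkowski space.*

Next let $H=\Delta_h+U$ on $X$, with $U\in C^\infty(\Sigma,\mathbb R)$. Its integrated density of states is

$$\mathsf N_H(E):=\int_{\hat\Gamma}\#\{\text{eigenvalues of }H_\chi\text{ below }E\}\,d\chi .$$

Let $E_0$ be the lowest eigenvalue of $H$ on $\Sigma$. It is also the bottom of the spectrum on $X$.

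**Corollary 3.2 (Borg theorem for metrics).** *Suppose that, for some $c>0$,*
$$\mathsf N_H(E_0+E)=cE^{n/2}+o(E^{n/2+1})\qquad(E\downarrow0).$$
*Then $(X,h)$ is isometric to $\mathbb R^n$ and $U\equiv E_0$. In particular, a periodic metric with the density of states of Euclidean $n$-space is flat.*

For a closed Riemannian $n$-manifold $M$, let $Z^{(2)}(s)$ be the integral of the diagonal heat kernel of the universal cover over a fundamental domain. We call $\pi_1(M)$ *exceptional* if it is virtually nilpotent, is not virtually abelian, and has growth degree exactly $n$.

**Theorem 3.3.** *Suppose that $Z^{(2)}(s)=cs^{-n/2}+o(s^{-n/2-1})$ as $s\to\infty$, with $c>0$. Then $M$ is flat or $\pi_1(M)$ is exceptional. The fundamental group of a closed aspherical manifold is never exceptional.*

We make no claim about exceptional groups. The next two results concern the ordinary spectrum.

**Theorem 3.4.** *A closed real-analytic Riemannian manifold $M$ is flat in each of the following cases.*

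**(a)** *$M$ has no contractible closed geodesic, and $\int_Ma_j=0$ for all $j\ge1$. The latter holds if $M$ is isospectral to a flat manifold.*

**(b)** *$M$ is isospectral to a flat manifold $F$ and $\pi_1(M)$ is not exceptional. Moreover, no contractible closed geodesic of $M$ has the same length as a non-contractible one, or as a closed geodesic of $F$.*

The quotients of $S^3\times\mathbb H^3$ show that the condition on geodesics cannot be dropped in (a).

**Corollary 3.5.** *Let $h$ be a smooth $\mathbb Z^n$-periodic metric on $\mathbb R^n$. If $(\mathbb R^n/m\mathbb Z^n,h)$ is isospectral to some flat torus for infinitely many $m\in\mathbb N$, then $h$ is flat.*

When eigenvalues are labelled by characters, finitely many suffice. For a unitary character $\chi$ of $\pi_1(M)$, let $e(\chi)$ be the lowest eigenvalue of the Laplacian twisted by $\chi$.

**Theorem 3.6.** *A closed Riemannian $n$-manifold is a flat torus if and only if there are characters $\chi_1,\dots,\chi_n$ and a positive definite matrix $(G_{ij})$ such that*
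$$e(\chi_i)=G_{ii},\qquad e(\chi_i^2)=4G_{ii},\qquad e(\chi_i\chi_j^{\pm1})=G_{ii}\pm2G_{ij}+G_{jj}\quad(i<j).$$

### 3.2 Proof strategy and novelty

**Low frequencies.** The short-time heat coefficients have no useful sign in high dimensions. The first correction at the opposite end of the spectrum does: by (2.2) it is an integral of squared $H^{-1}$-norms. This sign is known in homogenisation theory [6]. What we add is its use for the inverse problem, its extension to stationary spacetimes, and the analysis of equality.

**Rigidity.** The correction vanishes only if the primitives of the $\theta_\zeta$ with $Q(\zeta)=0$ solve both the wave equation and the eikonal equation. The eikonal equation makes the metric conformally flat. The wave equation then makes the conformal factor constant.

**Closed manifolds.** The spectrum of $M$ gives the contractible part of the wave trace only near $t=0$, whereas Theorem 3.3 needs large times. The analytic Poisson relation lets us continue it to all $t$.

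## 4 Proof of the Borg theorem

### 4.1 The lowest band

Let $\zeta=(\lambda,\xi)$ and $\chi=e^{i\xi}$, and let $\phi_\zeta$ be a primitive of $\vartheta_\zeta$ on $X$. The substitution $v=e^{i\phi_\zeta}w$ turns $dv-i\lambda va$ into $e^{i\phi_\zeta}(dw+iw\alpha_\zeta)$. Since $\delta\alpha_\zeta=0$, it makes $P_\chi(\lambda)$ unitarily equivalent to

$$P_\zeta w=Lw-2i\,h^{-1}(\alpha_\zeta,dw)+q_\zeta w\quad\text{on }L^2(\Sigma,\nu).$$

In particular,

$$P_\zeta1=q_\zeta .\tag{4.1}$$

The eigenvalues of $P_\zeta$ are continuous in $\zeta$. We denote the lowest by $\mu(\zeta)$.

**Lemma 4.1.** *We have $\mu(\zeta)\le Q(\zeta)$, with strict inequality if $q_\zeta$ is not constant. Near $\zeta=0$, the function $\mu$ is even and real-analytic, and*
$$\mu(\zeta)=Q(\zeta)-B(\zeta)+O(|\zeta|^6).$$

*Proof.* The constant function has Rayleigh quotient $Q(\zeta)$. If it is a minimiser, it is an eigenfunction, and then $q_\zeta$ is constant by (4.1).

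The family $P_\zeta$ is polynomial in $\zeta$ with fixed domain $H^2(\Sigma)$, and $0$ is a simple eigenvalue of $P_0=L$. So $\mu$ and its spectral projection are analytic near $0$. Since $P_{-\zeta}$ is the complex conjugate of $P_\zeta$, the function $\mu$ is even.

Write the eigenfunction as $1+w$ with $w\perp1$. By (4.1) and selfadjointness, the two components of the eigenvalue equation are

$$(\Pi P_\zeta\Pi-\mu)w=-\Pi q_\zeta,\qquad\mu=Q(\zeta)+\langle q_\zeta,w\rangle .$$

On functions of mean zero, $(\Pi P_\zeta\Pi-\mu)^{-1}=L^{-1}+O(|\zeta|)$ in operator norm. As $q_\zeta$ is quadratic in $\zeta$, we get $\mu=Q-B+O(|\zeta|^5)$. Evenness removes the term of order five. ∎

**Proof of Theorem 3.1(a).** Choose a small ball $\mathcal U$ about $0$ in $V$. By Lemma 4.1 there are $c,C>0$ such that

$$\mu(\lambda,\xi)\ge c|\xi|^2-C\lambda^2\qquad(\xi\in\mathcal U,\ \lambda\text{ small}).\tag{4.2}$$

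The operators $P_\chi(0)$ are non-negative. Their kernel is zero for $\chi\ne1$ and one-dimensional for $\chi=1$. By compactness of $\hat\Gamma$, the following hold for small $\lambda$: the second eigenvalue of every $P_\chi(\lambda)$ is positive, and the first is positive outside the image of $\mathcal U$. Lemma 2.2 gives

$$\mathsf N(\lambda)=\operatorname{vol}\{\xi\in\mathcal U:\mu(\lambda,\xi)<0\}.$$

Put $\xi=\lambda\eta$. By (4.2) we may restrict $\eta$ to a fixed ball, which we choose to contain $\overline{\mathcal E}$ in its interior. On this ball

$$F(\lambda^2,\eta):=\lambda^{-2}\mu(\lambda,\lambda\eta)=Q(1,\eta)-\lambda^2B(1,\eta)+O(\lambda^4)$$

is analytic in $(\lambda^2,\eta)$. Zero is a regular value of $Q(1,\cdot)$. Hence $\operatorname{vol}\{F(\varepsilon,\cdot)<0\}$ is smooth near $\varepsilon=0$, where it has value $c_0$ and derivative $c_1$. Multiplying by $\lambda^k$ proves (a). ∎

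**Proof of Theorem 3.1(b).** For $\xi\in\lambda\mathcal E$ we have $\mu(\lambda,\xi)\le Q(\lambda,\xi)<0$. The image of $\lambda\mathcal E$ in $\hat\Gamma$ has measure $c_0\lambda^k$, so the claim follows from Lemma 2.2. ∎

### 4.2 Rigidity

**Proposition 4.2.** *Suppose that $k\ge n$ and that $q_{(1,\xi)}\equiv0$ for every $\xi\in\partial\mathcal E$. Then $k=n$ and the spacetime is trivial.*

*Proof.* For each $x\in\Sigma$, the quadratic form $\zeta\mapsto q_\zeta(x)$ vanishes on the null cone of $Q$. Any such form is a multiple of $Q$. To see this, choose coordinates with $Q=|z|^2-z_0^2$ and write the form as $Az_0^2+2z_0\,b\cdot z+C(z)$. Evaluating at $(1,\pm z)$ with $|z|=1$ gives $b=0$ and $C(z)=-A|z|^2$. Therefore

$$q_\zeta(x)=f(x)\,Q(\zeta)\tag{4.3}$$

for a smooth function $f$ with $\int f\,d\nu=1$.

At a point where $f\ne0$, the form (4.3) is non-degenerate. So the linear map $\zeta\mapsto\theta_\zeta$ into the cotangent space at that point is injective. This gives $k+1\le n+1$. Hence $k=n$ and the map is bijective.

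Fix a basis of $\mathbb R\times V$, and let $y^0,\dots,y^n$ be primitives of the corresponding forms $\theta_\zeta$. Near any point where $f\ne0$, these are coordinates in which

$$\mathsf g^{ij}=-fQ^{ij},\qquad\sqrt{|\det\mathsf g|}=\text{const}\cdot|f|^{-(n+1)/2},$$

where $(Q^{ij})$ is constant and invertible. The equations $\Box_{\mathsf g}y^i=0$ become

$$Q^{ij}\,\partial_j\big(f\,|f|^{-(n+1)/2}\big)=0 .$$

Since $n\ge2$, it follows that $df=0$ wherever $f\ne0$. Thus $d(f^2)=0$ on $\Sigma$, and so $f\equiv1$.

It remains to show that the coordinates are global. Write $\vartheta_{(1,0)}=d\varphi$ with $\varphi\in C^\infty(\Sigma)$. Define $\Psi:X\to V^*$ by $d\langle\Psi,\xi\rangle=\vartheta_{(0,\xi)}$. This is a local diffeomorphism with $\Psi(\gamma x)=\Psi(x)+\gamma$, where $\Gamma$ is regarded as a lattice in $V^*$.

The pullback of a Euclidean metric by $\Psi$ is $\Gamma$-invariant, hence complete. So $\Psi$ is a covering map, and therefore a diffeomorphism. By (4.3), the diffeomorphism $(t,x)\mapsto(t+\varphi(x),\Psi(x))$ carries $\mathsf g$ to the constant metric with inverse $-Q$. Both $\Gamma$ and the flow of $\partial_t$ become translations. ∎

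**Proof of Theorem 3.1(c).** Clearly (3) implies (2), and by (a) it implies (1).

(1) ⇒ (4). By (2.2), $B(1,\xi)=0$ on $\partial\mathcal E$. So $q_{(1,\xi)}$ is constant there, and its mean is $Q(1,\xi)=0$. Proposition 4.2 applies.

(2) ⇒ (4). Suppose that the spacetime is not trivial. By Proposition 4.2, the set of $\xi\in\lambda\,\partial\mathcal E$ with $q_{(\lambda,\xi)}\not\equiv0$ is non-empty, and it is relatively open.

The $\Lambda$-translates of $\lambda\mathcal E$ are disjoint and strictly convex. So only finitely many points of $\lambda\,\partial\mathcal E$ lie in the closure of another translate. As $k\ge2$, we can choose $\xi$ in the set above and different from these points.

Lemma 4.1 gives $\mu(\lambda,\xi)<0$, and this persists near $\xi$. Hence $P_\chi(\lambda)$ has a negative eigenvalue on a set of positive measure outside the image of $\lambda\mathcal E$. Thus $\mathsf N(\lambda)>c_0\lambda^k$.

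(4) ⇒ (3). In the trivial case $k=n$, $\Sigma$ is a torus and $\nu$ is its Haar measure. Constant covectors are invariant, closed and divergence free, so they are the forms $\theta_\zeta$. Hence $q_\zeta\equiv Q(\zeta)$.

By (4.1), $e^{i\phi_\zeta}$ is then an eigenfunction of $P_\chi(\lambda)$ with eigenvalue $Q(\lambda,\xi)$. As $\xi$ runs through the coset $\chi$, these functions are a fixed unimodular function times all characters of $\Sigma$. They therefore form an orthonormal basis. Lemma 2.2 gives $\mathsf N(\lambda)=\operatorname{vol}\{\xi:Q(\lambda,\xi)<0\}=c_0\lambda^k$.

For the last assertion of the theorem, comparison with (a) gives $k=n$, $c=c_0$ and $c_1=0$. ∎

### 4.3 Proof of Corollary 3.2

Let $\psi>0$ be the ground state of $H$ on $\Sigma$, and put $\mathsf g:=\psi^{4/(n-1)}(dt^2-h)$. Up to a positive constant, the form $p_\lambda$ of this spacetime is

$$\int_\Sigma\big(|dv|_h^2-\lambda^2|v|^2\big)\psi^2\,dv_h=\big\langle\psi v,(H_\chi-E_0-\lambda^2)\psi v\big\rangle .$$

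It follows that

$$\mathsf N(\lambda)=\mathsf N_H(E_0+\lambda^2).\tag{4.4}$$

By Theorem 3.1 the spacetime is trivial. Then $\partial_t$ has constant length, so $\psi$ is constant and $U\equiv E_0$. Finally $(X,h)$ is, up to scale, a spacelike hyperplane of Minkowski space. ∎

## 5 Proof of the theorems on closed manifolds

### 5.1 Proof of Theorem 3.3

We use two known facts.

- If $Z^{(2)}(s)$ is bounded below by a power of $s$ for large $s$, then $\pi_1(M)$ is virtually nilpotent and $Z^{(2)}(s)\asymp s^{-D/2}$, where $D$ is its degree of growth. This combines theorems of Varopoulos and Gromov; see [11, 23, 27].
- A finitely generated nilpotent group has $D=\sum_jj\,r_j$, where $r_j$ is the rank of the $j$-th quotient of its lower central series [2].

By the first fact, $\pi_1(M)$ is virtually nilpotent with $D=n$. If it is not exceptional, it contains a subgroup $\Gamma\cong\mathbb Z^n$ of some finite index $m$. Let $X$ be the universal cover and $\Sigma=X/\Gamma$. The Bloch decomposition, (4.4) and Theorem 3.1(a) give

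$$mZ^{(2)}(s)=\int_0^\infty e^{-sE}\,d\mathsf N_\Delta(E)=\kappa_0c_0s^{-n/2}+\kappa_1c_1s^{-n/2-1}+O(s^{-n/2-2}),$$

where $\kappa_j=\int_0^\infty e^{-E}E^{n/2+j}\,dE>0$. Hence $c_1=0$, and $M$ is flat by Corollary 3.2.

Now suppose that $M$ is aspherical and $\pi_1(M)$ is virtually nilpotent with $D=n$. Take a torsion-free nilpotent subgroup of finite index. It is the fundamental group of a closed aspherical $n$-manifold, and also of a nilmanifold of dimension $\sum r_j$. Thus $\sum r_j=n=\sum j\,r_j$, so $r_j=0$ for $j\ge2$. Its commutator subgroup is then finite, hence trivial. So $\pi_1(M)$ is not exceptional. ∎

### 5.2 The analytic Poisson relation

Let $M$ be closed and real-analytic, with universal cover $X$ and deck group $\pi$. Let $u(t,x,y)$ be the Schwartz kernel of $\cos(t\sqrt\Delta)$ on $X$. It is supported in $\{d(x,y)\le|t|\}$. For a subset $S\subset\pi$ invariant under conjugation and inversion, put

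$$W_S(t):=\int_M\sum_{\gamma\in S}u(t,x,\gamma x)\,dv(x).$$

The sum is locally finite, and $W_S$ is an even distribution. We have $W_\pi=\operatorname{Tr}\cos(t\sqrt{\Delta_M})$. The contractible part $W_{\{1\}}$ is the cosine transform of the density of states of $X$. It is therefore tempered, and

$$Z^{(2)}(s)=(4\pi s)^{-1/2}\int_{\mathbb R}e^{-t^2/4s}\,W_{\{1\}}(t)\,dt .\tag{5.1}$$

We use the following standard properties of the analytic wavefront set $\mathrm{WF}_A$.

- Suppose that $Pu=0$, where $P$ has analytic coefficients and real principal symbol $p$. Then $\mathrm{WF}_A(u)\subset p^{-1}(0)$, and $\mathrm{WF}_A(u)$ is invariant under the Hamilton flow of $p$ wherever the fibre derivative of $p$ is non-zero [13, 24].
- Pullback by an analytic map whose conormal directions avoid $\mathrm{WF}_A$ takes $\mathrm{WF}_A$ into its pullback [14, §8.5].
- After integration over a compact analytic fibre, only covectors with zero fibre component can remain in $\mathrm{WF}_A$ [14, §8.5].

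**Lemma 5.1.** *Suppose that $t_0>0$ is not the length of a closed geodesic whose free homotopy class lies in $S$. Then $W_S$ is analytic near $t_0$.*

*Proof.* The kernel $u$ is annihilated by $\partial_t^2+\Delta_x$ and by $\partial_t^2+\Delta_y$. So every $(t,\tau;x,\xi;y,\eta)\in\mathrm{WF}_A(u)$ satisfies $\tau^2=|\xi|^2=|\eta|^2\ne0$. Moreover $\mathrm{WF}_A(u)$ is invariant under the Hamilton flows of $\tau^2-|\xi|^2$ and $\tau^2-|\eta|^2$.

Consider first a point with $t=0$. The support property gives $x=y$. Run the first flow forwards and the second backwards by the same amount. Then $t$ stays zero, so $x$ and $y$ stay equal. Their velocities are $-2\xi^\sharp$ and $2\eta^\sharp$, and hence $\xi=-\eta$.

The first flow moves a general point of $\mathrm{WF}_A(u)$ to $t=0$. It follows that $(x,\xi)$ and $(y,-\eta)$ are joined by a cotangent geodesic of length $|t|$.

Since $\tau\ne0$, we may restrict $u$ to $y=\gamma x$, and then sum and integrate. An analytic singularity of $W_S$ at $t_0$ requires a point of $\mathrm{WF}_A(u)$ with $t=t_0$, $y=\gamma x$ and $\xi+\gamma^*\eta=0$ for some $\gamma\in S$. The corresponding geodesic projects to a closed geodesic of length $t_0$ in the class of $\gamma^{\pm1}$, which is excluded. ∎

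### 5.3 Proof of Theorem 3.4

For an analytic metric, Hadamard's series converges near the diagonal and represents the wave kernel [12; 9, Ch. 5]. On the diagonal this says that, for some $\varepsilon>0$ and $|t|<\varepsilon$,

$$u(t,x,x)=\sum_{j\ge0}a_j(x)R_j(t),\qquad R_j(t):=\frac{|t|^{2j-n}}{4^j\pi^{(n-1)/2}\,\Gamma\!\big(j+\frac{1-n}2\big)} .$$

Here $\Gamma$ denotes the gamma function, and the singular $R_j$ are defined by analytic continuation in $j$. The terms with $2j>n$ are continuous, and their sum converges uniformly.

In both cases of the theorem all heat invariants vanish. Therefore

$$W_{\{1\}}=\operatorname{vol}(M)\,R_0\quad\text{on }(-\varepsilon,\varepsilon).\tag{5.2}$$

We claim that $W_{\{1\}}$ is analytic on $(0,\infty)$. In case (a) this is Lemma 5.1. In case (b) it remains to consider a length $t_0$ of a contractible closed geodesic. By isospectrality,

$$W_{\{1\}}=\operatorname{Tr}\cos(t\sqrt{\Delta_F})-W_{\pi\setminus\{1\}} .$$

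Both terms on the right are analytic near $t_0$, by the hypothesis and Lemma 5.1 applied to $F$ and to $M$. This proves the claim.

Both sides of (5.2) are even and analytic away from $0$, so they agree on $\mathbb R$. By (5.1),

$$Z^{(2)}(s)=\operatorname{vol}(M)(4\pi s)^{-n/2}\qquad\text{for all }s>0 .$$

In case (b), Theorem 3.3 now shows that $M$ is flat.

In case (a), recall from the Lyusternik–Fet argument that $\pi_j(M)\ne0$ for some $j\ge2$ produces a contractible closed geodesic [16]. So $M$ is aspherical, and Theorem 3.3 applies again. ∎

### 5.4 Proof of Corollary 3.5

Let $M_m=\mathbb R^n/m\mathbb Z^n$. The quantity $m^{-n}\operatorname{Tr}e^{-s\Delta_{M_m}}$ is the average of $\operatorname{Tr}e^{-s\Delta_\chi}$ over the characters with $\chi^m=1$. It therefore tends to the function $Z^{(2)}(s)$ of $M_1$.

If $M_m$ is isospectral to the flat torus $\mathbb R^n/L_m$, Poisson summation shows that this quantity equals

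$$\operatorname{vol}(M_1)(4\pi s)^{-n/2}\,\Theta_m(s),\qquad\Theta_m(s):=\sum_{\ell\in L_m}e^{-|\ell|^2/4s}.$$

Let $\rho_m$ be the length of a shortest non-zero vector of $L_m$. If $\rho_m\le R$ along a subsequence, then $s^{n/2}Z^{(2)}(s)\ge C\sum_{j\in\mathbb Z}e^{-j^2R^2/4s}$ with $C>0$. The right side is unbounded as $s\to\infty$, which contradicts the expansion in Section 5.1.

So $\rho_m\to\infty$. A ball of radius $r$ contains at most $(1+2r/\rho_m)^n$ points of $L_m$, and hence $\Theta_m(s)\to1$. Thus $Z^{(2)}(s)=\operatorname{vol}(M_1)(4\pi s)^{-n/2}$, and Theorem 3.3 applies. ∎

### 5.5 Proof of Theorem 3.6

On a flat torus, $e(e^{i\xi})=|\xi|^2$ for small $\xi$. Any basis of sufficiently short classes therefore has the stated property.

Conversely, let $u$ be a normalised ground state for a character $\chi$. The function $w:=u^2/|u|$, extended by zero, is locally Lipschitz and $\chi^2$-equivariant, and $|w|=|u|$. Almost everywhere,

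$$|dw|^2=4|du|^2-3\big|d|u|\big|^2 .$$

On $\{u\ne0\}$ this follows from polar coordinates. On $\{u=0\}$ all three differentials vanish almost everywhere. Hence

$$e(\chi^2)\le4e(\chi)-3\,\big\|d|u|\big\|^2 .$$

By hypothesis, each $\chi_i$ thus has a ground state $u_i$ with $|u_i|\equiv1$.

If $u$ is equivariant and $|u|\equiv1$, then $\omega=-i\bar u\,du$ is a real closed form on $M$, and $\Delta u=(|\omega|^2+i\,d^*\omega)u$. If $u$ is an eigenfunction, it follows that $|\omega|^2$ is constant and equal to the eigenvalue. In particular $|\omega_i|^2\equiv G_{ii}$.

The Rayleigh quotients of $u_iu_j$ and $u_i\bar u_j$ are the means of $|\omega_i\pm\omega_j|^2$. Their sum is

$$2G_{ii}+2G_{jj}=e(\chi_i\chi_j)+e(\chi_i\chi_j^{-1}).$$

So both functions are ground states, and $|\omega_i+\omega_j|^2\equiv G_{ii}+2G_{ij}+G_{jj}$. Thus $\langle\omega_i,\omega_j\rangle\equiv G_{ij}$.

Local primitives of the $\omega_i$ are therefore coordinates in which the metric is constant. So $M$ is flat and has a global parallel coframe, which means that it is a flat torus. ∎

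## 6 Literature

The one-dimensional theorem is due to Borg [4]. Higher-dimensional versions for potentials were studied by Eskin, Ralston and Trubowitz [8] and by Knörrer and Trubowitz [17]; see the survey [19]. The idea of splitting a wave trace by homotopy classes and continuing the pieces analytically in time goes back to [8], where it is used for potentials on a flat torus.

The quadratic behaviour of the lowest band is classical [15]. Kotani and Sunada [18] described long-time heat asymptotics on abelian covers through harmonic forms and the Albanese map. The sign of the quartic term in Lemma 4.1 was found by Conca, Orive and Vanninathan [6] for periodic operators in divergence form on $\mathbb R^n$, where this term is called the Burnett tensor.

Harmonic forms of constant length also govern the equality case in Vernicos' characterisation of flat tori by the Dirichlet eigenvalues of large metric balls [28]. The passage from null solutions of the wave equation to a conformal map, and then to an isometry, has a counterpart in the work of Oksanen, Rakesh and Salo [22] on the Lorentzian Calderón problem. Marques, Neves and Sun [21] study the analogous rigidity question for the volume spectra of all finite covers of a torus.

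The Poisson relation is due to Chazarain [5] and to Duistermaat and Guillemin [7]; for its analytic form see Bardos, Lebeau and Rauch [1]. Lemma 5.1 is a version of it for the universal cover, and we claim no novelty for it.
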